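\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Po}{\mathcal{P}}

\begin{document}

\title[Lyapunov functions for polynomial vector fields]{Continuous Lyapunov functions for stable equilibria of polynomial vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable nondegenerate equilibrium of a polynomial vector field need not have a continuous Lyapunov function, the least dimension of an example being four. In a suitable fixed dimension and degree the fields that do have one form a complete analytic set, so no Borel condition on the coefficients characterizes them. In the same dimension and degree the hierarchy of orders of stability of Ura, Auslander and Seibert is strict at every countable ordinal, and every H\"older exponent occurs as the best regularity of a Lyapunov function.
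\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

An equilibrium of a vector field is stable if it has a Lyapunov function, that is, a continuous positive definite function that does not increase along the solutions. The converse holds if the function may depend on time \cite{Pe}. It also holds, with a smooth function independent of time, if the equilibrium is asymptotically stable \cite{Ms}. In general it fails, as was known to Krasovskii; see \cite{Kr} and \cite{BR2}. Auslander and Seibert \cite{AS}, using the prolongations of Ura \cite{U}, explained the failure. There is a notion of stability of order $\alpha$ for every ordinal $\alpha\geq 1$, order $1$ is ordinary stability, and a continuous Lyapunov function exists exactly when the equilibrium is stable of all orders. Bacciotti and Rosier \cite{BR1} showed further that a continuous Lyapunov function does not ensure a Lipschitz one, nor a Lipschitz one a $C^1$ one.

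The standard examples of these phenomena depend on infinitely many equilibria or limit cycles accumulating at a point of the line or of the plane, and they are not analytic. This leaves the converse problem for analytic and polynomial fields. Does stability imply the existence of a continuous Lyapunov function, at least when the equilibrium is nondegenerate? If not, can the fields that have one be recognized from their coefficients, or after a bounded number of the steps of \cite{AS}? We know of no answer in the literature. The examples of \cite{AE}, \cite{LF} and \cite[Section 10.6]{Q} exclude analytic or semialgebraic Lyapunov functions, but they are asymptotically stable and therefore have smooth ones. Korda \cite{Ko} proved that stability of polynomial fields is undecidable, and Shevchenko, Liu and Liu \cite{SLL} proved that asymptotic stability of homogeneous polynomial fields is $\Sigma^0_1$-complete. These results concern properties that are Borel in the coefficients.

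We answer both questions in the negative. In Section \ref{S:low} we show that for nondegenerate equilibria of analytic fields the converse theorem is true up to dimension three and false from dimension four on. The rest of the paper is about the second question. In Section \ref{S:barrier} we describe a situation in which the Lyapunov functions of a field are governed by a closed subset of $[0,1]$. The main result, Theorem \ref{T:universal}, says that every closed subset containing $0$ arises in this way from a member of one polynomial family, whose linear part is a rotation. In Section \ref{S:class} we deduce that having a continuous Lyapunov function is a complete analytic property of the coefficients, and a $\Sigma^1_1$-complete one for integer coefficients. We also obtain polynomial examples for all the countable orders of stability and for all the degrees of regularity mentioned above.

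Several of the ideas are borrowed. The relation between orders of stability and derived sets is that of the scalar examples of \cite{AS} and \cite{BS}. Replacing integer unknowns of a Diophantine equation by real ones at the price of a penalty term is Richardson's device \cite{Ri}; he used the sine, and we use the resonances of a forced linear oscillator. The source of non-Borelness is Hurewicz's theorem on uncountable compact sets, see \cite{Ke}. Westrick \cite{W} obtained a completeness theorem from a similar transfinite closure of a relation in symbolic dynamics.

In what follows $X$ is an analytic vector field on $\R^N$ with $X(0)=0$. The origin is \emph{nondegenerate} if $DX(0)$ is invertible. An \emph{arc} from $x$ to $y$ is a solution on an interval $[0,T]$, $T\geq0$, that starts at $x$ and ends at $y$. A \emph{Lyapunov function} is a continuous function $V\geq 0$ on a neighbourhood $U$ of $0$ that vanishes only at $0$ and satisfies $V(y)\leq V(x)$ whenever there is an arc in $U$ from $x$ to $y$. We let $D_1$ be the closure in $\R^N\times\R^N$ of the set of pairs $(x,y)$ such that there is an arc from $x$ to $y$. For an ordinal $\alpha>1$ we let $D_\alpha$ be the closure of the union of the transitive hulls of the relations $D_{\alpha'}$, $1\leq\alpha'<\alpha$. The origin is \emph{stable of order $\alpha$} if $(0,y)\in D_\alpha$ implies $y=0$. For $\alpha=1$ this is equivalent to stability in the sense of Lyapunov \cite{AS}.

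The derived set of order $\beta$ of a closed set $C$ is denoted $C^{(\beta)}$, with $C^{(0)}=C$, and $\mathcal H^\theta$ is the Hausdorff measure of dimension $\theta$. The set $\N$ contains $0$, and the interval $(a,b)$ is empty when $a\geq b$. An open subset of $\R$ or $\R^2$ is \emph{effectively open} if it is the union of a recursively enumerable family of rational open intervals or rectangles. Its complement is then \emph{effectively closed}.

\section{Equilibria in low dimensions}\label{S:low}

The planar field $x^2(x-y,\,x+y)$ shows in an elementary way what can go wrong. Its solutions follow an expanding spiral but make at most half a turn, because they cannot cross the line of equilibria $x=0$. A continuous function that does not increase along the half turns cannot increase along the whole spiral. To get a nondegenerate equilibrium we shall replace the points of that line by periodic orbits.

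For the positive direction we need Lyapunov's theorem on a pair of purely imaginary eigenvalues, see \cite{Ly} or \cite{Bi}. Let $X$ be analytic on $\R^2$ or $\R^3$, with linear part $(-\omega y,\omega x)$ or $(-\omega y,\omega x,\mu u)$, where $\omega\neq0$ and $\mu<0$. The theorem says that if the origin is neither asymptotically stable nor unstable, then $X$ has a local analytic first integral $F=x^2+y^2+(\text{terms of higher order})$. In $\R^3$ it also has an analytic invariant surface $u=f(x,y)$ tangent at $0$ to the plane $u=0$.

\begin{thm}\label{T:low}
If $N\leq3$ then every stable nondegenerate equilibrium of an analytic field on $\R^N$ has a $C^\infty$ Lyapunov function. If $N\geq4$ there is a polynomial field of degree five on $\R^N$, with integer coefficients, for which the origin is stable and nondegenerate but has no Lyapunov function.
\end{thm}

\begin{proof}
Let $N\leq3$. If the origin is asymptotically stable we apply \cite{Ms}. Otherwise, since it is stable and nondegenerate, $DX(0)$ has a pair of nonzero imaginary eigenvalues, and the remaining eigenvalue, if there is one, is negative. So the theorem just quoted applies. For $N=2$ we take $V=F$ and for $N=3$ we take $V=F+(u-f)^2$. The derivative of $u-f$ along $X$ vanishes on the invariant surface, hence it equals $(\mu+o(1))(u-f)$. Thus $V$ is a Lyapunov function.

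For $N=4$ we consider on $\C^2$ the system
\[
 \dot z_1=iz_1+(1+i)qz_1,\qquad \dot z_2=iz_2+qz_2,\qquad q=(\Rea z_1\bar z_2)^2 .
\]
The set $q=0$ is invariant and on it the flow is a rotation. Off this set the angle $\varphi=\arg z_1\bar z_2$ satisfies
\[
 \dot\varphi=\frac{d}{dt}\log|z_1|=\frac{d}{dt}\log|z_2|=|z_1z_2|^2\cos^2\varphi .
\]
Hence $\varphi$ stays between two consecutive odd multiples of $\pi/2$, and the norm of a solution grows by a factor less than $e^\pi$. The origin is therefore stable.

Suppose $V$ is a Lyapunov function. For $\rho>0$ let $\Gamma(\rho,\varphi)$ be the circle $\{(\rho e^{i(t+\varphi)},\rho e^{it})\mid t\in\R\}$. If $\varphi\in\pi/2+\pi\mathbb Z$ this is a periodic orbit, so for small $\rho$ the function $V$ has on it a constant value $V(\rho,\varphi)$. For small $\eta>0$ a solution that starts on $\Gamma(\rho,\varphi+\eta)$ reaches $\Gamma(\rho e^{\pi-2\eta},\varphi+\pi-\eta)$ in finite time. Letting $\eta\to0$ we get $V(\rho e^\pi,\varphi+\pi)\leq V(\rho,\varphi)$. Consequently
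\[
 0<V(\rho,\varphi)\leq V(\rho e^{-m\pi},\varphi-m\pi)\longrightarrow0\qquad(m\to\infty),
\]
a contradiction. For $N>4$ we add $N-4$ equations $\dot u_j=-u_j$.
\end{proof}

\section{Barrier sets}\label{S:barrier}

A solution of the scalar equation $\dot r=\operatorname{dist}(r,C)$ crosses every compact interval that misses the closed set $C$ and never passes a point of $C$. We shall see that it suffices to have the first of these properties for limits of arcs rather than for the arcs themselves. This leaves enough room for polynomial examples.

\begin{defn}\label{D:barrier}
Let $C$ be a closed subset of $[0,1]$ that contains $0$. We say that $C$ is a \emph{barrier set} for $X$ if there are a number $h\in(0,1)$, a locally Lipschitz function $M:\R^N\to[0,h]$ and a continuous curve $\sigma:[0,h)\to\R^N$, smooth on $(0,h)$, with the following properties.
\begin{itemize}
\item[(a)] $M(\sigma(r))=r$, and the sets $\{M\leq r\}$, $0<r<h$, form a neighbourhood base at the origin.
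\item[(b)] If there is an arc from $x$ to $y$ then $(M(x),M(y))\cap C=\emptyset$.
\item[(c)] If $0<a<b<h$ and $[a,b]\cap C=\emptyset$, then there is a sequence of arcs whose initial points tend to $\sigma(a)$, whose end points tend to $\sigma(b)$, and on which the maximum of $M$ tends to $b$.
\end{itemize}
\end{defn}

Note that by (a) the function $M$ vanishes exactly at the origin, and $\sigma(0)=0$.

\begin{prop}\label{P:order}
Let $C$ be a barrier set for $X$ and let $\beta$ be an ordinal. The origin is stable of order $1+\beta$ if and only if $0\in C^{(\beta+1)}$.
\end{prop}

\begin{proof}
We prove the following two statements by induction on $\beta$.
\begin{itemize}
\item[($A_\beta$)] If $(x,y)\in D_{1+\beta}$ then $(M(x),M(y))\cap C^{(\beta)}=\emptyset$.
\item[($B_\beta$)] If $0\leq a<b<h$ and $(a,b)\cap C^{(\beta)}=\emptyset$ then $(\sigma(a),\sigma(b))\in D_{1+\beta}$.
\end{itemize}
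The conclusion of $(A_\beta)$ defines a closed set of pairs, so $(A_0)$ follows from (b). Let $\beta'<\beta$ and let $x_0,\dots,x_m$ be points with $(x_j,x_{j+1})\in D_{1+\beta'}$ for $j<m$. By $(A_{\beta'})$, every point of $C^{(\beta')}$ in $(M(x_0),M(x_m))$ is one of the numbers $M(x_j)$. This open interval therefore misses $C^{(\beta'+1)}$, which contains $C^{(\beta)}$. Passing to the closure we get $(A_\beta)$.

Since $D_{1+\beta}$ is closed and $\sigma$ is continuous, it is enough to prove $(B_\beta)$ when $a>0$ and $[a,b]$ misses $C^{(\beta)}$. For $\beta=0$ we use (c). If $\beta>0$ then, by compactness, $[a,b]\cap C^{(\beta')}$ is finite for some $\beta'<\beta$. Its points divide $[a,b]$ into finitely many intervals to which $(B_{\beta'})$ applies. Hence $(\sigma(a),\sigma(b))$ is in the transitive hull of $D_{1+\beta'}$.

Taking $x=0$ in $(A_\beta)$ and $a=0$ in $(B_\beta)$, we see that the origin is stable of order $1+\beta$ exactly when $C^{(\beta)}$ meets every interval $(0,b)$ with $b>0$. This means that $0\in C^{(\beta+1)}$.
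\end{proof}

In the next proof we use Frostman's lemma \cite[Theorem 8.8]{Ml}: a compact set $K\subset\R$ with $\mathcal H^\theta(K)>0$ carries a nonzero measure $\mu$ such that $\mu(I)\leq|I|^\theta$ for all intervals $I$.

\begin{prop}\label{P:functions}
Let $C$ be a barrier set for $X$ and let $0<\theta\leq1$.
\begin{itemize}
\item[(i)] $X$ has a Lyapunov function if and only if $C\cap[0,b]$ is uncountable for every $b>0$.
\item[(ii)] $X$ has a $\theta$-H\"older Lyapunov function if and only if $\mathcal H^\theta(C\cap[0,b])>0$ for every $b>0$.
\item[(iii)] If $X$ has a Lyapunov function that is $C^1$ off the origin, then $C\cap[0,b]$ has an interior point for every $b>0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $V$ be a Lyapunov function and let $b\in(0,h)$ be so small that $V$ is defined on $\{M\leq b\}$. Put $g=V\circ\sigma$ on $[0,b]$. By (c) and the continuity of $V$, the function $g$ is nonincreasing on every component of $(0,b)\setminus C$. Let $0<\ell<g(b)$ and let $r$ be the least point at which $g(r)=\ell$. Since $g<\ell$ on $[0,r)$, we must have $r\in C$. Thus
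\[
 g(C\cap(0,b))\supset(0,g(b)),
\]
and $C\cap[0,b]$ is uncountable. If $V$ is $\theta$-H\"older then $g$ is locally $\theta$-H\"older on $(0,b)$, so it maps $\mathcal H^\theta$-null sets to Lebesgue null sets. Hence $\mathcal H^\theta(C\cap[0,b])>0$. If $V$ is $C^1$ off the origin then $g'>0$ on some subinterval of $(0,b)$, and this subinterval is contained in $C$. We have proved (iii) and the necessity in (i) and (ii).

Suppose now that the condition in (i) holds. For $j\geq1$ choose a nonatomic probability measure $\mu_j$ on $C\cap[0,1/j]$ and put
\[
 G(r)=\sum_{j\geq1}2^{-j}\mu_j([0,r]).
\]
The function $G$ is continuous and nondecreasing, and on $[0,1]$ it vanishes only at $0$. It is constant on the closure of any open interval that misses $C$. By (b), $G\circ M$ is a Lyapunov function. Under the condition in (ii) we take instead for $\mu_j$ the measure given by Frostman's lemma. Then $G$ is $\theta$-H\"older, and so is $G\circ M$ near the origin.
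\end{proof}

\section{The vector fields $X_\lambda$}\label{S:fields}

We begin by listing the closed sets with one parameter. Let $I_0,I_1,\dots$ be a computable list of the bounded rational open intervals in which each of them appears infinitely often. Let $W_e$ be the $e$-th recursively enumerable subset of $\N$. For $x\in\{0,1\}^{\N}$ put $\lambda(x)=\sum_i2x_i3^{-i-1}$. For each finite binary word $p$ choose, computably, a rational open interval $J_p\subset(-1,3/2)$ that contains $\lambda(x)$ exactly when $x$ begins with $p$. Let $\Omega\subset\R^2$ be the union of the rectangles
\[
 J_p\times I_i\quad(i<|p|,\ p_i=1)\qquad\text{and}\qquad(e+\tfrac32,e+\tfrac52)\times I_i\quad(e\in\N,\ i\in W_e).
\]
This set is effectively open. For $\lambda\geq0$ we define the closed set
\[
 C_\lambda=\{0\}\cup\{r\in[0,1]\mid(\lambda,r)\notin\Omega\}.
\]
Then
\begin{equation}\label{E:list}
 C_{\lambda(x)}=\{0\}\cup\Bigl([0,1]\setminus\bigcup_{x_i=1}I_i\Bigr),\qquad
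 C_{e+2}=\{0\}\cup\Bigl([0,1]\setminus\bigcup_{i\in W_e}I_i\Bigr).
\end{equation}
So every closed subset of $[0,1]$ that contains $0$ is some $C_\lambda$, and if it is effectively closed then $\lambda$ can be taken to be an integer.

The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mt} states that every recursively enumerable subset of $\N^4$ is the projection of the set of zeros in some $\N^s$ of a polynomial with integer coefficients. We need it in the following form.

\begin{lem}\label{L:Q}
There is a polynomial $Q(\lambda,r,n_1,\dots,n_s)$ with integer coefficients such that for every $\lambda\geq0$:
\begin{itemize}
\item[(i)] if $r\in C_\lambda\setminus\{0\}$ then $Q(\lambda,r,n)\leq-1$ for all $n\in\N^s$;
\item[(ii)] if $0<a<b<1$ and $[a,b]\cap C_\lambda=\emptyset$ then there is $n\in\N^s$ such that $Q(\lambda,r,n)\geq1$ for all $r\in[a,b]$.
\end{itemize}
\end{lem}

\begin{proof}
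Let $S$ be the set of all $(k,l,p,q)\in\N^4$ such that $k\geq1$ and the closed rectangle
\[
 \{(\lambda,r)\mid|k\lambda-p|\leq1,\ |kr-q|\leq l\}
\]
is contained in $\Omega$. By compactness $S$ is recursively enumerable. Let $P(n)$, where $n=(k,l,p,q,n_5,\dots,n_s)$, be a polynomial whose zeros in $\N^s$ project onto $S$, and put
\[
 Q=l^2\bigl(1-P(n)^2-(k\lambda-p)^2\bigr)-(kr-q)^2-1 .
\]
If $n\in\N^s$ and $Q>-1$ then $P(n)=0$, $|k\lambda-p|<1$ and $|kr-q|<l$. Hence $(\lambda,r)\in\Omega$, which proves (i).

For (ii) let $m=(a+b)/2$ and choose $t>(b-a)/2$ such that $\{\lambda\}\times[m-t,m+t]\subset\Omega$. By Dirichlet's theorem there are $k,p\in\N$ with $k\to\infty$ and $k\lambda-p\to0$. Put $q=\lfloor km\rfloor$ and $l=\lfloor kt\rfloor$. For large $k$ we have $(k,l,p,q)\in S$, and we complete this quadruple to a zero $n$ of $P$. Then $Q/k^2$ converges, uniformly on $[a,b]$, to the positive function $t^2-(r-m)^2$.
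\end{proof}

We can now define the fields. Let $d$ be the total degree of $Q$ and put
\[
 \kappa=d+4,\qquad B=(\kappa+1)(2d+4)+d+2 .
\]
The phase space is $\C^{2s+3}$, with coordinates $z,z_0,z_1,y_1,\dots,y_s,v_1,\dots,v_s$. We write
\[
 r=|z|^2,\qquad\xi=z_1\bar z_0,\qquad\eps=|\xi|^2,\qquad\gamma=\eps^{d+1},\qquad\delta=\eps^B .
\]
Where $\eps\neq0$ we also write
\[
 \zeta=\frac{(1-\eps)\xi^2}{\eps},\qquad\tau=\eps^2|1-\zeta|^2,\qquad\nu_j=\frac{|y_j|^2}{\eps},\qquad u_j=\frac{v_j}{\eps^\kappa z_0},
\]
and
\[
 \Phi(r,\nu,u)=Q(\lambda,r,\nu)-2\bigl(1+Q(\lambda,r,\nu)^2\bigr)\sum_{j=1}^s(1-|u_j|^2)^2 .
\]
The field $X_\lambda$ is given by
\begin{equation}\label{E:field}
\begin{aligned}
 \dot z&=(i+\tau\delta\Phi)z,\qquad\dot z_0=iz_0,\qquad\dot z_1=i(1+\tau)z_1,\qquad\dot y_j=iy_j,\\
 \dot v_j&=iv_j+2\tau\Bigl((i\nu_j-\gamma)v_j+\frac{\gamma\eps^\kappa z_0}{1-\zeta}\Bigr).
\end{aligned}
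\end{equation}
The denominators cancel. Indeed,
\[
 \frac{\tau}{\eps}=\eps-2(1-\eps)\Rea\xi^2+\eps(1-\eps)^2,\qquad\frac{\tau}{1-\zeta}=\eps\bigl(\eps-(1-\eps)\bar\xi^2\bigr).
\]
Moreover $\eps^dQ(\lambda,r,\nu)$ and $\eps^{2\kappa+1}|u_j|^2=|v_jz_1|^2$ are polynomials, and $B\geq2d+4\kappa+2$, so $\delta\Phi$ is a polynomial too. Thus $X_\lambda$ is a polynomial field on $\R^N$, $N=4s+6$, whose coefficients are polynomials in $\lambda$ with integer coefficients. Its linear part is multiplication by $i$, and it coincides with its linear part on the set $\eps=0$.

The quantities $|z_0|$, $|z_1|$ and $|y_j|$ are first integrals. Hence so are $\eps$, $\gamma$, $\delta$, $\nu_j$ and
\[
 H=|z_0|^2+|z_1|^2+\sum_{j=1}^s|y_j|^2 .
\]
From here on we work in the region $H\leq\frac12$, where $\eps\leq H^2/4\leq\frac1{16}$. If also $\eps>0$ then
\[
 |\zeta|=1-\eps,\qquad\tau\geq\eps^4,\qquad0\leq\nu_j\leq\eps^{-1},\qquad\eps\leq|z_0|\leq1,
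\]
and \eqref{E:field} gives
\begin{equation}\label{E:reduced}
 \dot r=2\tau\delta\Phi r,\qquad\dot\zeta=2i\tau\zeta,\qquad\dot u_j=2\tau\Bigl((i\nu_j-\gamma)u_j+\frac{\gamma}{1-\zeta}\Bigr).
\end{equation}
The last equation describes a damped oscillator of frequency $\nu_j$, driven by a signal that contains all the frequencies in $\N$. Termwise differentiation shows that it is satisfied by
\[
 u_j^*=\sum_{m=0}^\infty\frac{\gamma\zeta^m}{\gamma+i(m-\nu_j)} .
\]
Put $\psi_j=\eps^\kappa z_0u_j^*$ where $\eps>0$, and $\psi_j=0$ where $\eps=0$. The next lemma says that $|u_j^*|$ detects whether $\nu_j$ is an integer.

\begin{lem}\label{L:resonance}
Let $\eps>0$ and let $n_j\in\N$ be nearest to $\nu_j$. Then $|u_j^*|\leq2$. If $|u_j^*|\geq\frac12$ then $|\nu_j-n_j|\leq3\gamma$. If $\nu_j=n_j$ then $\bigl||u_j^*|-1\bigr|\leq(n_j+2)\eps$. The function $\psi_j$ is Lipschitz on the region $H\leq\frac12$.
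\end{lem}

\begin{proof}
For $m\neq n_j$ we have $|m-\nu_j|\geq\frac12$. So the moduli of the terms with $m\neq n_j$ add up to at most $2\gamma/\eps\leq2\eps\leq\frac18$. The remaining term has modulus
\[
 \frac{(1-\eps)^{n_j}\gamma}{|\gamma+i(n_j-\nu_j)|},
\]
and the first three assertions follow.

Regard the series as a function of $\zeta$, $\gamma$ and $\nu_j$. Its derivative in $\zeta$ is bounded by $\eps^{-2}$, and its derivatives in $\gamma$ and $\nu_j$ are bounded by $(\gamma\eps)^{-1}=\eps^{-d-2}$. The gradients of $\zeta$, $\gamma$ and $\nu_j$ with respect to the real coordinates are $O(\eps^{-2})$. Hence the gradient of $u_j^*$ is $O(\eps^{-\kappa})$, and that of $\psi_j$ is bounded where $\eps>0$. Since $|\psi_j|\leq2\eps^\kappa$, the function $\psi_j$ is continuous. The region is convex, and a segment either lies in the algebraic set $\eps=0$ or meets it in finitely many points. Thus $\psi_j$ is Lipschitz.
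\end{proof}

The variable $r$ itself can increase through a point of $C_\lambda$ while $u_j$ is far from $u_j^*$. To allow for this we put
\[
 E=\sum_{j=1}^s|v_j-\psi_j|,\qquad R=r+E .
\]
Along a solution with $\eps>0$ the difference $u_j-u_j^*$ satisfies the homogeneous part of the last equation in \eqref{E:reduced}. Therefore $E$ is differentiable along the solution and
\begin{equation}\label{E:decay}
 \dot E=-2\tau\gamma E .
\end{equation}

\begin{lem}\label{L:barrier}
For every $\lambda\geq0$ there is $h\in(0,\frac12)$ such that $\dot R<0$ at every point at which $H\leq h$, $\eps>0$ and $R\in C_\lambda\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $c$ be the value of $R$ at such a point. Then $0\leq r\leq c\leq1$ and $c-r=E\leq1$. The constants implied by the symbol $O$ below depend only on $\lambda$, and we can make $\eps$ as small as we please by decreasing $h$.

We claim first that
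\begin{equation}\label{E:negative}
 \Phi(c,\nu,u^*)\leq-\tfrac12 .
\end{equation}
If $|u_j^*|<\frac12$ for some $j$ then the left side is at most $Q-\frac98(1+Q^2)$, where $Q=Q(\lambda,c,\nu)$, and this is less than $-\frac12$. Otherwise Lemma \ref{L:resonance} yields $n\in\N^s$ with $|\nu_j-n_j|\leq3\gamma$ for all $j$. Since $\nu_j\leq\eps^{-1}$, Lemma \ref{L:Q}(i) gives
\[
 \Phi(c,\nu,u^*)\leq Q(\lambda,c,\nu)\leq Q(\lambda,c,n)+O(\eps^{-d}\gamma)\leq-1+O(\eps).
\]
So \eqref{E:negative} holds if $h$ is small.

Next, $\sum_j|u_j-u_j^*|\leq\eps^{-\kappa-1}E$, hence $|u_j|\leq3\eps^{-\kappa-1}$. The function $\Phi$ is a polynomial of degree at most $2d+4$ in $r$, $\nu_j$, $\Rea u_j$ and $\Ima u_j$. Its gradient on the segment from $(c,\nu,u^*)$ to $(r,\nu,u)$ is therefore $O(\eps^{-(\kappa+1)(2d+3)})$. It follows that
\[
 \delta\,|\Phi(r,\nu,u)-\Phi(c,\nu,u^*)|=O\bigl(\eps^{B-(\kappa+1)(2d+4)}E\bigr)=O(\eps\gamma E),
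\]
which is at most $\gamma E/2$ if $h$ is small. By \eqref{E:reduced}, \eqref{E:decay} and \eqref{E:negative},
\[
 \dot R=2\tau(\delta\Phi r-\gamma E)\leq-\tau(\delta r+\gamma E).
\]
The right side is negative because $r+E=c>0$.
\end{proof}

\begin{thm}\label{T:universal}
For every $\lambda\geq0$ the set $C_\lambda$ is a barrier set for $X_\lambda$. Consequently there are integers $N$ and $D$ such that every closed subset of $[0,1]$ containing $0$ is a barrier set for a polynomial field of degree at most $D$ on $\R^N=\C^{N/2}$ whose linear part is multiplication by $i$. If the set is effectively closed, the field can be chosen with integer coefficients.
\end{thm}

\begin{proof}
By \eqref{E:list} only the first statement needs proof. Take $h$ from Lemma \ref{L:barrier}. Define $M=\min(h,\max(H,R))$ where $H\leq\frac12$, and $M=h$ elsewhere. Since $M=h$ wherever $H\geq h$, Lemma \ref{L:resonance} shows that $M$ is locally Lipschitz. Let $\sigma(r)$ be the point with $z=\sqrt r$ and all the other coordinates zero. Condition (a) of Definition \ref{D:barrier} holds because $\psi_j$ is continuous and vanishes where $H=0$.

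To prove (b), let $c\in C_\lambda$ and $M(x)<c<h$. Then $H(x)<c$ and $R(x)<c$. Along the solution from $x$ the function $H$ is constant. If $\eps=0$ the solution is a rotation and $R$ is constant as well. If $\eps>0$ then $R$ never reaches $c$, since at the first moment when it did we should have $\dot R\geq0$, contrary to Lemma \ref{L:barrier}. Thus $M<c$ along the solution.

For (c) let $0<a<b<h$ with $[a,b]\cap C_\lambda=\emptyset$, and take $n$ from Lemma \ref{L:Q}(ii). For small $\eps>0$ consider the solution with initial point
\[
 z=\sqrt a,\qquad z_0=z_1=\eps^{1/4},\qquad y_j=\sqrt{n_j\eps},\qquad v_j=\psi_j .
\]
Along it $\nu=n$ and $u=u^*$. All its coordinates other than $z$ tend to zero with $\eps$, uniformly in time. By Lemma \ref{L:resonance}, for small $\eps$ we have $\Phi\geq\frac12$ whenever $r\in[a,b]$. Hence $\dot r\geq\eps^4\delta a$ as long as $r\in[a,b]$, and $r$ reaches $b$ for the first time at some finite $t_1$.

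Let $t_2\in[t_1,t_1+2\pi]$ be an integer multiple of $2\pi$. While $r\leq1$ the function $\Phi$ is bounded on our solution, independently of $\eps$. So $r=b+O(\eps)$ on $[t_1,t_2]$. Since $z(t)=\sqrt{r(t)}\,e^{it}$, the point reached at time $t_2$ tends to $\sigma(b)$ as $\eps\to0$. On $[0,t_2]$ we have $R=r$ and $H\to0$, so the maximum of $M$ tends to $b$. These arcs are as required.
\end{proof}

\begin{rem}
By the theorem on nine unknowns \cite{J} we can take $s=13$ in Lemma \ref{L:Q}, which gives $N=58$. We do not know the least dimension in which the results of the next section hold.
\end{rem}

\section{The class of fields with a Lyapunov function}\label{S:class}

Fix $N$ and $D$ as in Theorem \ref{T:universal}. Let $\Po$ be the finite dimensional affine space of the polynomial fields of degree at most $D$ on $\R^N$ that vanish at the origin and whose linear part is multiplication by $i$. Let $\Po(\mathbb Z)$ consist of those with integer coefficients. We show first that no countable part of the transfinite test of \cite{AS} suffices for the fields in $\Po$.

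\begin{thm}\label{T:orders}
For every countable ordinal $\alpha\geq2$ there is a field in $\Po$ for which the origin is stable of every order less than $\alpha$ but not of order $\alpha$. If $\alpha$ is recursive, the field can be chosen in $\Po(\mathbb Z)$.
\end{thm}

\begin{proof}
Put $K_0=\{0\}$. For a countable ordinal $\beta>0$ choose a nondecreasing sequence $\beta_j$ with $\sup_j(\beta_j+1)=\beta$ and put
\[
 K_\beta=\{0\}\cup\bigcup_{j\geq1}4^{-j}(1+K_{\beta_j}).
\]
The sets in this union are pairwise disjoint and relatively open in $K_\beta$, so by induction $K_\beta^{(\beta)}=\{0\}$. If $\beta$ is recursive, carrying out the construction by effective transfinite recursion along a notation for $\beta$ makes $K_\beta$ effectively closed. Now write $\alpha=1+\beta$ and apply Theorem \ref{T:universal} and Proposition \ref{P:order} to $K_\beta$.
\end{proof}

For a closed set $K\subset[0,1]$ we shall write
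\[
 \widehat K=\{0\}\cup\bigcup_{j\geq1}4^{-j}(1+K).
\]
This set is effectively closed if $K$ is, and every neighbourhood of $0$ in it contains a similar copy of $K$.

\begin{thm}\label{T:regularity}
There are fields in $\Po$ of each of the following kinds:
\begin{itemize}
\item[(i)] with a Lyapunov function, but with none that is H\"older of any exponent;
\item[(ii)] for a given $\theta\in(0,1)$, with a $\theta$-H\"older Lyapunov function, but with none that is H\"older of a larger exponent;
\item[(iii)] with a Lipschitz Lyapunov function, but with none that is $C^1$ off the origin.
\end{itemize}
In \textup{(i)} and \textup{(iii)}, and in \textup{(ii)} for rational $\theta$, the field can be chosen in $\Po(\mathbb Z)$.
\end{thm}

\begin{proof}
We apply Theorem \ref{T:universal} and Proposition \ref{P:functions} to $\widehat K$, where $K$ is a central Cantor set. At the $m$-th step of its construction, $m\geq 1$, each interval is replaced by its two end subintervals of relative length $a_m$. For (i) we take $a_m=3^{-m}$, so that $K$ has Hausdorff dimension zero. For (ii) we take $a_m=2^{-1/\theta}$, so that $0<\mathcal H^\theta(K)<\infty$. For (iii) we take $a_m=\frac12(1-4^{-m})$, so that $K$ is nowhere dense and has positive length. When the sequence $a_m$ is computable, $K$ is effectively closed.
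\end{proof}

The stable fields form a Borel subset of $\Po$. Indeed, stability means that for every $m$ there is $k$ such that no arc leads from $\{|x|<1/k\}$ to $\{|x|>1/m\}$, and for fixed $m$ and $k$ this is a closed condition on the field. We are going to see that the situation is different for Lyapunov functions.

We use three standard facts, for which we refer to \cite{Ke} and \cite{Sa}. The trees on $\N$ that have an infinite branch form a complete analytic set. For every $\Sigma^1_1$ set $A\subset\N$ there is a uniformly computable sequence of trees $T_n$ such that $n\in A$ exactly when $T_n$ has an infinite branch. Finally, if $\Psi$ is arithmetical then the set of $n$ for which $\Psi(n,f)$ holds for some hyperarithmetical $f$ is $\Pi^1_1$.

A continuous function on a ball $B_m=\{|x|\leq1/m\}$ will be coded by a sequence of polynomials $p_k$ with rational coefficients that converges to it and satisfies $|p_k-p_{k+1}|\leq2^{-k}$ on $B_m$. The function is called hyperarithmetical if it has a hyperarithmetical code. Every computable function is of this kind.

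\begin{thm}\label{T:complete}
Let $\mathcal L$ be the set of the fields in $\Po$ that have a Lyapunov function.
\begin{itemize}
\item[(i)] $\mathcal L$ is a complete analytic set. In particular it is not Borel.
\item[(ii)] The problem whether a field in $\Po(\mathbb Z)$ belongs to $\mathcal L$ is $\Sigma^1_1$-complete under many-one reductions. It remains so for fields that are known to be stable.
\item[(iii)] Some field in $\Po(\mathbb Z)$ has a Lyapunov function but no hyperarithmetical one.
\end{itemize}
\end{thm}

\begin{proof}
Consider the pairs $(X,V)\in\Po\times C(B_m)$ such that $V(0)=0$, $V>0$ elsewhere, and $V$ does not increase along the arcs in the interior of $B_m$. The first two conditions define a $G_\delta$ set. The third defines a closed set, since its failure persists under small changes of $X$ and $V$. The union over $m$ of the projections of these sets of pairs is $\mathcal L$, so $\mathcal L$ is analytic.

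For $X\in\Po(\mathbb Z)$ the same conditions are arithmetical in $X$, $m$ and a code of $V$. Indeed, the extrema of $V$ on rational annuli are computable from the code. A failure of the third condition is witnessed by an arc with rational initial point and rational duration, and such witnesses can be enumerated because the solutions are computable on their intervals of existence \cite{GZB}. Thus the problem in (ii) is $\Sigma^1_1$, and the existence of a hyperarithmetical Lyapunov function is a $\Pi^1_1$ property of $X$.

We turn to the lower bounds. Call a binary word $0^n1b$, where $n\in\N$ and $b\in\{0,1\}$, a block with exponent $n$. Every binary sequence is, in a unique way, either an infinite succession of blocks or a finite succession of blocks followed by zeros. Given a tree $T$ on $\N$, let $K_T$ be the set of the numbers $\lambda(x)$, $x\in\{0,1\}^{\N}$, such that every nonempty finite initial segment of the sequence of exponents of $x$ belongs to $T$. This set is closed and contains $0$. If $T$ has no infinite branch then only eventually zero sequences occur, so $K_T$ is countable. If $T$ has an infinite branch then $K_T$ is uncountable, since the digits $b$ are free. By Propositions \ref{P:order} and \ref{P:functions}, a field with barrier set $\widehat K_T$ is always stable, and it has a Lyapunov function exactly when $T$ has an infinite branch.

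It remains to choose such a field continuously and computably. Let $K_{T,i}$ be the union of the closed intervals of the $i$-th step in the construction of the ternary Cantor set whose binary address contains no initial succession of blocks excluded by $T$. The sets
\[
 F_{T,i}=[0,4^{-i}]\cup\bigcup_{1\leq j\leq i}4^{-j}(1+K_{T,i})
\]
decrease to $\widehat K_T$. Each of them is a finite union of rational closed intervals, computable from finitely many values of the characteristic function of $T$. Define $x(T)\in\{0,1\}^{\N}$ by putting $x(T)_i=1$ exactly when $\overline{I_i}\cap F_{T,i}=\emptyset$. Every interval is listed infinitely often, so by compactness the intervals $I_i$ with $x(T)_i=1$ have union $\R\setminus\widehat K_T$. By \eqref{E:list} we get $C_{\lambda(x(T))}=\widehat K_T$. The map $T\mapsto X_{\lambda(x(T))}$ is continuous, and (i) follows from Theorem \ref{T:universal}.

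If the trees $T_n$ are uniformly computable, there is a computable function $e(n)$ such that $W_{e(n)}=\{i\mid x(T_n)_i=1\}$. Then $C_{e(n)+2}=\widehat K_{T_n}$, and $n\mapsto X_{e(n)+2}$ is the reduction needed for (ii).

A $\Sigma^1_1$-complete set is not $\Pi^1_1$. Hence the fields in $\Po(\mathbb Z)$ with a hyperarithmetical Lyapunov function form a proper subset of $\mathcal L\cap\Po(\mathbb Z)$, which is (iii).
\end{proof}

\end{document}
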